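\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm, amssymb, amsmath}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\dr}{\partial}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\op}{\overline{\pi}}

\title[Homogenized conductivity at the percolation threshold]{The homogenized conductivity of percolation has zero slope at the critical point}
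\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the homogenized conductivity of bond percolation on $\Z^d$ as the density $p$ of open edges decreases to its critical value $p_c$. We show that in every dimension $d \ge 3$, the conductivity is $O((p-p_c)^t)$ for some $t > 1$. It is therefore differentiable at $p_c$, with derivative zero. The proof constructs small cutsets in the critical medium, and bounds the cost of repairing them after a Bernoulli perturbation.
\end{abstract}

\maketitle

\section{Introduction}

Give to each edge of $\Z^d$, independently, the conductance $1$ with probability $p$ and the conductance $0$ otherwise. Seen from far away, this network behaves like a homogeneous conductor. Its conductivity $\sigma(p)$ is positive above the percolation threshold $p_c$ and vanishes below it.

This paper is about the way in which $\sigma$ leaves the value $0$. We prove that in every dimension $d \ge 3$, there exists $t > 1$ such that
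\begin{equation}
\label{e:intro}
\sigma(p) \le C (p-p_c)^t \qquad (p \ge p_c).
\end{equation}

\medskip

We have two reasons for looking at this question. The first comes from the perturbation theory of homogenized coefficients. For uniformly elliptic media, Mourrat \cite{mourrat} obtained a first-order expansion in the Bernoulli parameter around each of its values, and presented it as a step towards understanding the conductivity of percolation near the threshold. Duerinckx and Gloria \cite{dg} then proved analyticity in the elliptic case, and Gu and Zhao \cite{gz} proved that $\sigma$ is smooth on $(p_c,1]$. The estimate \eqref{e:intro} gives the first-order expansion at the one point that was left, the critical point.

The second reason is older. Experiments and simulations show that the conductivity starts with a horizontal tangent \cite{lt,kirk}, although the density $\theta(p)$ of the infinite cluster grows at least linearly. Dead ends carry no current, which leads to upper bounds of the order of $\theta(p)^2$. This does not account for the observation in dimension $3$, where numerically $\theta(p)^2 \approx (p-p_c)^{0.84}$. A proof of \eqref{e:intro} must also use the resistance of the part of the cluster that does carry current.

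\medskip

The argument can be summarized as follows. Write $p = p_c+\eps$, and view the medium as a Bernoulli perturbation of the critical one. Up to a constant, $\sigma(p)$ is at most $L^{2-d}$ times the conductance of an annulus of size $L$. At $p_c$, we find cutsets which show that this conductance is at most $L^{d-3+o(1)}$. We then add the perturbation one edge at a time, and put in the cutset each new edge that would join the two sides. When the cutset has $m$ edges, about $\sqrt{mL^d}$ closed edges at most touch both sides, and a proportion $\eps$ of them will be opened. The procedure thus stabilizes around $m = \eps^2 L^d$. The current cannot tell the new edges from the old ones, so the new edges dissipate only a proportion $\eps$ of the energy. Their contribution to the conductance is then at most of order $\eps^3 L^d$. The choice $L = 1/\eps$ gives $\sigma(p) \le \eps^{1-o(1)}$. A further power is gained because the two sides fill only a small part of the annulus.

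Most of the work lies in the construction of the critical cutsets. We distinguish two situations. If the probability of being connected to distance $r$ decays faster than $r^{-1/2}$, then few edges belong to crossing paths, and we can cut all of them. At scales where it decays more slowly, we show that hyperscaling holds, so that there are few disjoint crossings. We need not decide which situation occurs, and both may occur at different scales.

\medskip

We now turn to earlier work. Inequalities between the conductivity exponent and other critical exponents go back to Chayes and Chayes \cite{cc}. Golden \cite{golden} obtained numerical bounds on it, among them $t \ge 1$, for a hierarchical model of the backbone. For $d \ge 11$, Gu, Hutchcroft and Li \cite{ghl} recently proved that $\sigma(p)$ is of order $(p-p_c)^3$. For the critical triangular lattice, the existence of a resistance exponent is proved in \cite{dmmy}. To the best of my knowledge, for $3 \le d \le 10$, even the bound $\sigma(p) = O(p-p_c)$ was not known.

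The knowledge of critical percolation in these dimensions has advanced quickly since the proof of the inequality conjectured by Kozma and Nitzan \cite{kn}. We rely on the preprint of Feng \cite{feng}, which proves that the one-arm probability decays polynomially. The same result was announced by Demin, see the account in \cite{feng}. The scales that we call regular are essentially those used by Feng. Quasi-multiplicativity and scaling relations for $d = 3$ are the subject of the very recent preprint \cite{qm}. We do not use it, and section~\ref{s:volume} may overlap with it in that dimension.

Three other ideas are borrowed. The count of edges touching two clusters is due to Aizenman, Kesten and Newman \cite{akn}. Lemma~\ref{l:tight} is a weighted form of Hutchcroft's universal tightness \cite{hut}. The use of the capacity of a cluster in section~\ref{s:capacity} is modelled on the theory of the Gaussian free field on metric graphs \cite{dpr}.

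The exponent that we obtain is only slightly larger than $1$, while simulations give a value close to $2$ for $d = 3$. We do not prove that $\log \sigma(p)/\log(p-p_c)$ converges, and the method does not give \eqref{e:intro} for $d = 2$.

\section{Definitions and notations}

\subsection{Conductivity and conductance}
Let $d \ge 3$. We attach independent uniform variables on $[0,1]$ to the edges of $\Z^d$. We set $\omega^{(p)}_e = 1$, and call $e$ \emph{open}, if the variable of $e$ is at most $p$, and we set $\omega^{(p)}_e = 0$ otherwise. A configuration is identified with its set of open edges. The homogenized matrix is $\sigma(p)$ times the identity, where
\begin{equation}
\label{e:defsigma}
\sigma(p) = \inf_{\psi} \ \sum_{i=1}^d \E\Big[ \omega^{(p)}_{0,\e_i} \big( \1_{i=1} + \psi(\e_i) - \psi(0) \big)^2 \Big],
\end{equation}
and the infimum is over stationary square-integrable fields $\psi$. We refer to \cite{ad} for homogenization on percolation clusters.

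We write $|x|$ for the supremum norm, $\La_n = \{x \in \Z^d : |x| \le n\}$, and $\dr \La_n = \{x \in \Z^d : |x| = \lceil n \rceil\}$. For an integer $L \ge 1$, let $\mathcal{A}_L$ be the subgraph spanned by $\{L \le |x| \le 4L\}$. A \emph{crossing} is a self-avoiding open path of $\mathcal A_L$ from $\dr \La_L$ to $\dr \La_{4L}$. A \emph{cutset} is a set of open edges that meets every crossing. The conductance of the annulus is
$$
\cE_L(p) = \min \Big\{ \sum_{e} \omega_e^{(p)} |\nabla u(e)|^2 \ : \ u(x) = 1 \text{ if } |x| \le L, \ u(x) = 0 \text{ if } |x| \ge 4L \Big\}.
$$

\subsection{Regular scales}
Until the end of section~\ref{s:cutsets}, only the critical configuration $\omega = \omega^{(p_c)}$ is considered. Let $K_n$ be the cluster of the origin in the graph $\La_n$, and let $\pi(n) = \P[0 \lra \dr \La_n]$.

We fix $a \in (0,1/2)$, which will be taken close to $1/2$ in section~\ref{s:cutsets}. An integer $r \ge 1$ is \emph{regular} if
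$$
\pi(s) \le (r/s)^a \, \pi(r) \qquad (0 < s \le r).
$$
For instance, a maximizer of $s^a \pi(s)$ over $\{1,\ldots,n\}$ is regular. For regular $r$, we put $\op(s) = (1 \vee (r/s))^a \pi(r)$. Then $\pi(r) \ge c r^{-a}$, and the BK inequality (see \cite{grimmett}) gives
\begin{equation}
\label{e:twopoint}
\P[x \lra y] \le C \, \op(1 \vee |x-y|)^2 .
\end{equation}

\medskip

\noindent \textbf{Organization of the paper.} Section~\ref{s:known} collects the results taken from elsewhere. Section~\ref{s:capacity} bounds the capacity of a cluster. This is used in section~\ref{s:volume} to find the volume of long clusters at regular scales. The critical cutsets are built in section~\ref{s:cutsets} and repaired in section~\ref{s:perturb}. The main result is Theorem~\ref{t:main}, stated and proved in section~\ref{s:expansion}.

\medskip

\noindent \textbf{Notation.} The constants $c, C \in (0,\infty)$ depend only on $d$ and $a$, and may vary between occurrences. When a large scale $r$ is given, we write $\ell = (\log r)^2$, and call \emph{negligible} a quantity that is $O(r^{-k})$ for every $k$, or an event of such probability. The total mass of a non-negative function $\mu$ on $\Z^d$ is $|\mu|$, and $\langle \mu, f \rangle = \sum_x \mu(x) f(x)$. For $A \subset \Z^d$, the set $kA$ is the sum of $k$ copies of $A$.

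\section{Known estimates}
\label{s:known}

The following statements are Theorem~1, Theorem~2 and Proposition~3 of \cite{feng}.

\begin{thm}[arms and fixed paths, \cite{feng}]
\label{t:feng}
\mbox{}
\begin{enumerate}
\item[(i)] There exists $\alpha > 0$ such that $\pi(n) \le C n^{-\alpha}$ for every $n \ge 1$.
\item[(ii)] Consider independent bond percolation, with arbitrary parameters, on a finite graph. Let $B$ and $T$ be sets of vertices, and let $o \notin B$ satisfy $\P[o \lra B] > 0$. Then
$$
\P[o \not\lra T \mid o \lra B] \le \max_{\gamma} \ \P[\gamma \not\lra T]^{1/3},
$$
where $\gamma$ ranges over the vertex sets of self-avoiding paths from $o$ to $B$, open or not.
\item[(iii)] There is no sequence of regular integers $r_k \to \infty$ such that, for every $u > 0$, $\pi(\lfloor u r_k \rfloor)/\pi(r_k)$ tends to $1$.
\end{enumerate}
\end{thm}

The argument that leads from (iii) to (i) in \cite{feng} also gives a relative version of (i).

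\begin{lem}[decay after a regular scale]
\label{l:decay}
For every $\delta > 0$, there exists $\kappa > 0$ such that $\pi(r^{1+\delta}) \le r^{-\kappa} \pi(r)$ for every large regular $r$.
\end{lem}
\begin{proof}
Suppose not. Along a sequence of regular $r \to \infty$, the non-decreasing function $f(u) = -\log \pi(e^u)$ then increases by $o(\log r)$ over $I = [\log r, (1+\delta)\log r]$. By the Hardy--Littlewood maximal inequality, there are $\zeta \to 0$ and $u_0$ in the middle third of $I$ such that $|f(u) - f(u_0)| \le \zeta |u-u_0|$ on $I$. Once $\zeta \le a$, this inequality and the regularity of $r$ show that $\lceil e^{u_0} \rceil$ is regular. These integers contradict (iii).
\end{proof}

Let $G$ be a finite subgraph of $\Z^d$. We write $\cC_x$ for the cluster of $x$ in $G$, and $\tau(x,y) = \P[y \in \cC_x]$. For a function $\mu \ge 0$, restricted to $G$ if necessary, let
$$
\|\mu\|^2 = \sum_{x,y \in G} \mu(x) \mu(y) \tau(x,y) = \E\Big[ \sum_{\cC} \mu(\cC)^2 \Big],
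$$
where the last sum is over clusters. The second expression shows that $\|\cdot\|$ satisfies the triangle inequality.

\begin{lem}[tightness of the heaviest cluster, after \cite{hut}]
\label{l:tight}
For every $\mu \ge 0$ and $u \ge 0$,
$$
\P\big[ \max_{\cC} \mu(\cC) > u \|\mu\| \big] \le C e^{-cu}.
$$
\end{lem}
\begin{proof}
Let $m = 2\|\mu\|$, which bounds every value of $\mu$. The event $E$ that some open connected subgraph has mass at least $m$ has probability at most $1/4$. In a rooted spanning tree of a cluster, take a lowest vertex whose subtree has mass at least $m$. This subtree has mass at most $(2d+1)m$. Removing it and repeating, we see that a cluster of mass at least $(2d+1)km$ makes $E$ occur $k$ times disjointly. By the BK inequality, this has probability at most $4^{-k}$.
\end{proof}

Finally, we use two classical facts of additive combinatorics, see \cite[Chapters~2 and~6]{tv}.

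\begin{thm}[Balog--Szemer\'edi--Gowers, Pl\"unnecke--Ruzsa]
\label{t:additive}
Let $\lambda \ge 2$, and let $D \subset \Z^d$ be finite and non-empty. If the equation $x-y = x'-y'$ has at least $|D|^3/\lambda$ solutions in $D$, then there is $A \subset D$ with $|A| \ge \lambda^{-C}|D|$ and $|A-A| \le \lambda^C |A|$. Moreover, if a finite set $A$ satisfies $|A-A| \le \lambda |A|$, then $|kA - kA| \le \lambda^{2k}|A|$ for every $k \ge 1$.
\end{thm}

\section{The capacity of a cluster}
\label{s:capacity}

In this section, $r$ is large, and $G$ is a subgraph of $\Z^d$ that contains the origin and has at most $r^{3d}$ vertices. For $h \in (0,1/2]$ and a non-empty $A \subset \Z^d$, let
$$
\varphi_A(x) = h \, \E\big[ |\cC_x \cap (x+A)| \, ; \, |\cC_x| \le 1/h \big],
\qquad
\|\mu\|_A^2 = \sum_{x-y \in A-A} \mu(x)\mu(y)\tau(x,y).
$$
For $A = \Z^d$, the next result bounds the capacity of $\cC_0$ with respect to the kernel $\tau$. The freedom to choose $A$ will be used to rule out that connections follow a thin set of displacements.

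\begin{prop}[capacity bound]
\label{p:capacity}
Outside a negligible event, uniformly over $G$, $h$ and $A$, the following holds. If $|\cC_0| \le 1/h$, then every $\mu \ge 0$ supported on $\cC_0$ satisfies
$$
\langle \mu, \varphi_A \rangle \le C \ell^2 \|\mu\|_A.
$$
\end{prop}

Note that $\mu$ may depend on the configuration.

\begin{proof}
We have $\|\mu \1_{y-A}\| \le \|\mu\|_A$ for every $y$. By Lemma~\ref{l:tight} and a union bound over $y \in G$, for every deterministic $\mu \ge 0$ and every event $E$,
\begin{equation}
\label{e:heavy}
\E\Big[ \max_{y \in G} \max_{\cC} \mu\big(\cC \cap (y-A)\big) \, ; \, E \Big] \le \big( \ell \, \P[E] + C e^{-c\ell} \big) \|\mu\|_A .
\end{equation}
By monotonicity, the same bound holds for percolation on a subgraph of $G$.

\emph{Step 1: exploration.} Let $T$ contain each vertex with probability $h$, independently of everything else. We explore $\cC_0$ without looking at $T$. Start from $V_0 = \{0\}$. At step $i$, choose by a fixed rule an untested edge $e_i$ from $V_i$ to a vertex $v_i \notin V_i$. Test it, and add $v_i$ to the set if it is open. After at most $d r^{3d}$ steps no such edge is left, and the set found is $\cC_0$. All processes are constant from then on.

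Let $\cF_i$ be the information available before step $i$, and let $\P_i$ be the conditional law given $\cF_i$ and given that $e_i$ is closed. We put $\xi_i = \omega_{e_i} - p_c$ and
$$
Z_i = \P[\cC_0 \cap T = \emptyset \mid \cF_i], \qquad J_i = Z_i^{-1} \, \P_i[\cC_0 \cap T = \emptyset, \ \cC_{v_i} \cap T \ne \emptyset].
$$
Opening $e_i$ merges $\cC_{v_i}$ with $\cC_0$ and changes no other cluster. Hence $Z_{i+1} = Z_i(1-\xi_i J_i)$. In particular $J_i \le 1/(1-p_c)$, and by the strict concavity of the square root, $\sqrt{Z_i} \exp(c \sum_{j<i} J_j^2)$ is a supermartingale. If $|\cC_0| \le 1/h$, then $Z_\infty = (1-h)^{|\cC_0|} \ge 1/4$. Therefore
\begin{equation}
\label{e:qv}
\P\Big[ |\cC_0| \le 1/h, \ \sum_i J_i^2 > \ell \Big] \le 2 e^{-c\ell}.
\end{equation}

Let $E_i = \{v_i \notin \cC_0, \ \cC_{v_i} \cap T \neq \emptyset\}$. On this event, conditioning on $\cC_{v_i}$ and on $T \cap \cC_{v_i}$ amounts to deleting vertices from the graph in which $\cC_0$ lives. This can only make it more likely that $\cC_0$ avoids $T$. Since $\P_i[\cC_0 \cap T = \emptyset] \ge Z_i$, we obtain
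\begin{equation}
\label{e:influence}
\P_i[E_i] \le J_i.
\end{equation}

\emph{Step 2: a family of martingales.} Let $F_x$ be the event that $\cC_x \cap T$ consists of a single point, which belongs to $x+A$. Then $\P[F_x] \ge \varphi_A(x)/4$. The martingale
$$
U_i(x) = \P[F_x, \ x \notin \cC_0 \mid \cF_i]
$$
satisfies $U_\infty(x) = 0$ for $x \in \cC_0$. Its increments are $-\xi_i \Delta_i(x)$, where
$$
\Delta_i(x) = \P_i[F_x, \ x \in \cC_{v_i}, \ v_i \notin \cC_0].
$$
The event in this formula implies $E_i$, and implies that $x \in \cC_{v_i} \cap (y-A)$, where $y$ is the point of $\cC_{v_i} \cap T$. On $E_i$, the set $\cC_{v_i}$ is a cluster of $G \setminus V_i$, a graph in which no edge has been tested. By \eqref{e:heavy} and \eqref{e:influence},
\begin{equation}
\label{e:increment}
\langle \mu, \Delta_i \rangle \le b_i \|\mu\|_A, \qquad \text{where } b_i = \ell J_i + C e^{-c\ell}.
\end{equation}
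For each history of the exploration, this holds for all $\mu \ge 0$ simultaneously. Applying \eqref{e:heavy} to $\cC_0$, we also get that for all $\mu \ge 0$,
\begin{equation}
\label{e:initial}
\tfrac14 \langle \mu, \varphi_A \rangle \le \langle \mu, U_0 \rangle + C \ell \|\mu\|_A.
\end{equation}

\emph{Step 3: conclusion.} Let $Q(x) = (\sum_i \Delta_i(x)^2)^{1/2}$. By the Azuma--Hoeffding inequality, for each $s > 0$, the probability that $Q(x) \le s$ and $|U_\infty(x) - U_0(x)| > s\sqrt{\ell}$ is at most $2e^{-c\ell}$. We take a union bound over $x$ and over dyadic $s$ between $e^{-\ell}$ and $r^{3d}$. Outside a negligible event, this gives
\begin{equation}
\label{e:azuma}
U_0(x) \le 2\sqrt{\ell} \, \big(Q(x) + e^{-\ell}\big) \qquad (x \in \cC_0).
\end{equation}
Put $w_i(x) = \Delta_i(x)/Q(x)$, with $0/0 = 0$. Then $\sum_i w_i(x) w_i(y) \le 1$. The kernel defining $\|\cdot\|_A$ has non-negative entries, so $\sum_i \|\mu w_i\|_A^2 \le \|\mu\|_A^2$. By \eqref{e:increment} and the Cauchy--Schwarz inequality,
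$$
\langle \mu, Q \rangle = \sum_i \langle \mu w_i, \Delta_i \rangle \le \Big( \sum_i b_i^2 \Big)^{1/2} \|\mu\|_A.
$$
If $\sum_i J_i^2 \le \ell$, this is at most $C \ell^{3/2}\|\mu\|_A$. Since $|\mu| \le r^{3d/2}\|\mu\|_A$, the result follows from \eqref{e:qv}, \eqref{e:initial} and \eqref{e:azuma}.
\end{proof}

\section{The volume of long clusters}
\label{s:volume}

We first show that a long open path collects volume in proportion to its length.

\begin{lem}[collecting volume]
\label{l:collect}
Let $r$ be large and regular, let $s, M \ge 1$ be integers with $5Ms \le r^2$, and let $h \in (0,1/2]$. Put
$$
m = \E\big[1-(1-h)^{|K_s|}\big], \qquad q = \ell^{-1} \min\big(1, m/\op(s)\big).
$$
Then
$$
\P\big[ |K_{5Ms}| \le c \, qM/h \ \big| \ 0 \lra \dr\La_{5Ms} \big] \le 2 e^{-c qM}.
$$
\end{lem}
\begin{proof}
Attach a new leaf to each vertex of $G = \La_{5Ms}$, by an edge that is open with probability $h$. Let $T$ be the set of these leaves. Fix a path $\gamma$ from $0$ to $\dr\La_{5Ms}$ and $0 \le j < M$. Choose $s$ points of $\gamma$ with norms $5js+2s+1, \ldots, 5js+3s$, and let $\mu$ be the uniform probability on them. By \eqref{e:twopoint} and since $2a < 1$, we have $\|\mu\| \le C\op(s)$.

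Let $Y$ be the $\mu$-measure of the set of points $x$ that are connected to $T$ within $x+\La_s$. Then $\E[Y] = m$. If two such points lie in different clusters, their connections are disjoint. By the BK inequality and Lemma~\ref{l:tight},
$$
\E[Y^2] \le m^2 + \E\big[Y \max_{\cC} \mu(\cC)\big] \le m^2 + C(\ell m + e^{-c\ell}) \op(s).
$$
We may assume that $m \ge e^{-c\ell}$, since otherwise $qM \le 1$ and there is nothing to prove. Then $\P[Y > 0] \ge cq$. These events are independent for different values of $j$, so $\P[\gamma \not\lra T] \le e^{-cqM}$. Theorem~\ref{t:feng}(ii) yields
$$
\E\big[ (1-h)^{|K_{5Ms}|} \ \big| \ 0 \lra \dr\La_{5Ms} \big] \le e^{-cqM/3},
$$
and we conclude by Markov's inequality and the bound $1-h \ge e^{-2h}$.
\end{proof}

The next proposition says that at regular scales, \eqref{e:twopoint} is nearly sharp on average.

\begin{prop}[hyperscaling at regular scales]
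\label{p:hyper}
For every $\eta > 0$ and every large regular $r$,
$$
\E\big[ |K_{r^{1+\eta}}| \big] \ge r^{d-\eta} \, \pi(r)^2 .
$$
\end{prop}

\begin{proof}
Take a sequence of regular $r \to \infty$, and write $\pi = \pi(r)$. We write $X \lesssim Y$ if $X \le r^{o(1)} Y$ along the sequence, and $X \approx Y$ if also $Y \lesssim X$. A \emph{range} is a sequence $n$ of powers of $2$ with $r \le n \lesssim r$. It suffices to find a subsequence and a range along which $\E[|K_n|] \gtrsim r^d \pi^2$.

Let $w$ be the supremum of the exponents $w'$ such that $\P[|K_n| \ge r^{w'}] \gtrsim \pi$ for some range, along some subsequence. Then $1 \le w \le d$. By a diagonal argument, we can pass to a subsequence, and find a range $n$ and $W = r^{w+o(1)}$, such that
\begin{equation}
\label{e:attained}
\P[|K_n| \ge W] \gtrsim \pi.
\end{equation}
We fix these choices. By the definition of $w$, for every range $n'$ and every sequence $V$,
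\begin{equation}
\label{e:maximal}
\P[|K_{n'}| \ge V] \gtrsim \pi \quad \Longrightarrow \quad V \lesssim W.
\end{equation}
Applying this to a quantile of $|K_{n'}|$, we see that for every $\lambda$ with $1 \le \lambda \lesssim 1$,
\begin{equation}
\label{e:quantile}
\text{there exists } W' \approx W \text{ such that } \P[|K_{n'}| \ge W'] \le \pi/\lambda.
\end{equation}
In the first two steps, $G = \La_{2n}$. For a function $g \ge 0$ on $\Z^d$, we write $g[\nu] = \sum_{x,y} \nu(x)\nu(y) g(y-x)$.

\emph{Step 1: truncation of the two-point function.} We claim that for every $\lambda$ with $1 \le \lambda \lesssim 1$, there are functions $g^-, g^+ \ge 0$ on $\Z^d$ with the following properties.
\begin{enumerate}
\item[(a)] For every $\nu \ge 0$, \ $\|\nu\|^2 \le 2 g^-[\nu] + 2 g^+[\nu] + 2 (\pi|\nu|/\lambda)^2$.
\item[(b)] $|g^-| \le \pi W/\lambda$, and $\|g^-(\cdot - x)\| \le \pi^2 W/\lambda$ for every $x$.
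\item[(c)] $|g^+| \lesssim \pi W$ and $\sup g^+ \lesssim \pi^2$.
\item[(d)] $g^+(z) \le \P[z \in H]$, where $H$ is a random subset of $K_{4n}$ whose size is less than a deterministic $W' \approx W$.
\end{enumerate}
By \eqref{e:quantile}, choose $W' \approx W$ with $\P[|K_{4n}| \ge W'] \le \pi/(2\ell\lambda)$. For $s = 1,2,4,\ldots,4n$, let
$$
g_s(z) = \P\big[ z \in K_s \setminus K_{s/2}, \ |K_s| < W' \big],
$$
where $K_{1/2}$ is understood to be empty, and let $g = \sum_s g_s$. Then $g(z) = \P[z \in H]$, where $H$ is the largest of these sets $K_s$ having fewer than $W'$ points, or is empty if there is none.

If $z \in K_s \setminus K_{s/2}$ and $s \ge 2$, a self-avoiding open path from $0$ to $z$ leaves $\La_{s/2}$. We use the BK inequality if $|z| \le s/4$, and \eqref{e:twopoint} otherwise, to get
\begin{equation}
\label{e:gsup}
\sup g_s \lesssim \pi^2 (r/s)^{2a}.
\end{equation}
For $s = 1$ this is trivial. We next show that, uniformly over $s$,
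\begin{equation}
\label{e:gmass}
|g_s| \lesssim \pi W (s/r)^{1-a}.
\end{equation}
Let $h = 1/W'$, and let $m(s)$ and $q(s)$ be as in Lemma~\ref{l:collect}. Then $|g_s| \le 2W' m(s)$. For $s \le r/5$, we apply that lemma with $M = \lfloor r/(5s) \rfloor$. Either $q(s)M \le \ell$, or $|K_r| \ge c\,q(s) M W'$ with probability at least $\pi/2$. By \eqref{e:maximal}, applied to the worst value of $s$ for each $r$, we have $q(s) \lesssim s/r$ uniformly over $s \le r/5$.

Fix $\delta > 0$, and let $s_0$ be the largest power of $2$ below $r^{1-\delta}$. For $s \le s_0$, the last bound means that $m(s) \lesssim \op(s) s/r = \pi (s/r)^{1-a}$. For $s > s_0$,
$$
m(s) \le \pi(s_0) + m(s_0) \lesssim r^{a\delta} \pi \lesssim r^{\delta} \pi (s/r)^{1-a}.
$$
As $\delta$ is arbitrary, \eqref{e:gmass} follows.

For $x \in G$, the box $x + \La_{4n}$ contains $G$. Let $B_x$ be the event that the cluster of $x$ in this box has at least $W'$ points. Then $\tau(x,y) \le g(y-x) + \P[y \in \cC_x, B_x]$. By Lemma~\ref{l:tight},
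$$
\|\nu\|^2 \le g[\nu] + \sum_{x \in G} \nu(x) \, \E[\nu(\cC_x) ; B_x] \le g[\nu] + \frac{\pi}{\lambda} |\nu| \, \|\nu\|,
$$
and hence
\begin{equation}
\label{e:trunc}
\|\nu\| \le g[\nu]^{1/2} + \pi |\nu|/\lambda.
\end{equation}
We bound $g_{s'}[g_s]$ by $|g_s| \, |g_{s'}| \sup g_s$ when $s' \le s$, and by $|g_s|^2 \sup g_{s'}$ when $s' > s$. There are $O(\log r)$ values of $s'$, so \eqref{e:gsup}, \eqref{e:gmass} and \eqref{e:trunc} give
\begin{equation}
\label{e:gnorm}
\|g_s(\cdot - x)\| \lesssim \pi^2 W (s/r)^{1-2a},
\end{equation}
uniformly over $s$ and $x$. Let $g^-$ be the sum of the $g_s$ over $s \le r/\lambda'$, and let $g^+ = g - g^-$. Since $a < 1/2$, by \eqref{e:gmass} and \eqref{e:gnorm} we can choose $1 \le \lambda' \lesssim 1$ such that (b) holds. The other three properties follow from the estimates above.

\emph{Step 2: a set of good displacements.} By \eqref{e:attained} and \eqref{e:quantile}, there is $W_1 \approx W$ such that $W \le |K_n| \le |K_{4n}| < W_1$ with probability $\gtrsim \pi$. We apply Proposition~\ref{p:capacity} with $A = \Z^d$ and $h = 1/W_1$. By translation invariance, $\varphi_A \gtrsim \pi$ on $\La_n$. Hence there is a deterministic $\lambda_0$, with $1 \le \lambda_0 \lesssim 1$, such that with probability $\gtrsim \pi$, the function $\mu = \1_{K_n}$ satisfies
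\begin{equation}
\label{e:resonance}
|\mu| \ge W \quad \text{ and } \quad \|\mu\|^2 \ge \pi^2 |\mu|^2/\lambda_0.
\end{equation}
Take $g^\pm$, $H$ and $W'$ from Step 1 with $\lambda = 8\ell\lambda_0$, and let
$$
D = \big\{ z : g^+(z) \ge \pi^2/(8\lambda_0) \big\}.
$$
By (c), $|D| \lesssim W/\pi$. Since $\pi \ge cr^{-a}$, Lemma~\ref{l:tight} shows that there is a configuration that satisfies \eqref{e:resonance} and, for every $x \in G$,
$$
\sum_{y \in K_n} g^-(y-x) \le \ell \|g^-(\cdot-x)\|, \qquad |K_n \cap (x+D)| \le \ell \|\1_{x+D}\|.
$$
In this configuration, (b) gives $g^-[\mu] \le \pi^2|\mu|^2/(8\lambda_0)$, and then (a) gives $g^+[\mu] \ge \pi^2|\mu|^2/(4\lambda_0)$. The pairs whose difference is not in $D$ contribute at most half of this lower bound. By (c), there is thus an $x$ with $|K_n \cap (x+D)| \gtrsim W$, and so $\|\1_{x+D}\| \gtrsim W$.

We now use Step 1 a second time, with a new parameter $\tilde\lambda$, and call $\tilde g^\pm$ the functions obtained. For $\nu = \1_{x+D}$, the first and third terms in (a) add up to at most $2|D|\pi W/\tilde\lambda + 2(\pi|D|/\tilde\lambda)^2$. Since $|D| \lesssim W/\pi$, we can choose $\tilde\lambda \lesssim 1$ such that this is at most $\|\nu\|^2/2$. Thus
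$$
W^2 \lesssim \sum_z \tilde g^+(z) N(z), \qquad \text{where } N(z) = \big|\{(y,y') \in D^2 : y'-y = z\}\big|.
$$
The bound $N \le |D|$ and (c) show that $|D| \gtrsim W/\pi$, so that $|D| \approx W/\pi$. The Cauchy--Schwarz inequality and (c) show that $\sum_z N(z)^2 \gtrsim W^3/\pi^3 \approx |D|^3$. By Theorem~\ref{t:additive}, there is $A \subset D$ with
\begin{equation}
\label{e:doubling}
|A| \approx W/\pi \quad \text{ and } \quad |4dA - 4dA| \lesssim |A|.
\end{equation}

\emph{Step 3: the set $A$ is large.} We now take $G = \La_{8n}$. By (d), $\E[|H \cap A|] \gtrsim \pi^2|A| \approx \pi W$. By \eqref{e:quantile}, we can choose $W_2 \approx W$ such that
$$
\P[|K_{16n}| \ge W_2] \le \min\Big( \frac{\pi}{2}, \frac{\E[|H \cap A|]}{2W'} \Big).
$$
Let $h = 1/W_2$. For $x \in \La_r$, we have $x + \La_{4n} \subset G \subset x + \La_{16n}$, and so
$$
\varphi_A(x) \ge h \, \E\big[ |H \cap A| \, ; \, |K_{16n}| < W_2 \big] \gtrsim \pi.
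$$
The same bound holds for $\varphi_{SA}$, for each of the finitely many signed permutation matrices $S$.

With probability at least $\pi/2$, we have $0 \lra \dr\La_r$ and $|\cC_0| \le W_2$. Choose such a configuration in which Proposition~\ref{p:capacity} applies to every $SA$. For some $i$, the set $\cC_0 \cap \La_r$ contains a set $P_0$ of $r$ points with distinct $i$-th coordinates. Let $P \subset P_0$ satisfy $|P| \gtrsim r$. The proposition with $\mu = \1_P$, together with \eqref{e:twopoint}, gives
$$
\pi^2 r^2 \lesssim \sum_{\substack{x,y \in P \\ x-y \in S(A-A)}} \op(1 \vee |x-y|)^2.
$$
For fixed $\delta > 0$, the pairs with $|x_i - y_i| \le r^{1-\delta}$ contribute at most $C\pi^2 r^{2-\delta(1-2a)}$. Each of the other pairs contributes at most $\pi^2 r^{2a\delta}$. As $\delta$ is arbitrary, the sum has $\gtrsim r^2$ terms. Fixing a suitable $y$, we obtain $P' \subset P$ with $|P'| \gtrsim r$ and $P'-P' \subset S(2A-2A)$.

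We do this for each $S$ in turn. This leaves a set $P \subset P_0$ with $|P| \gtrsim r$ such that, for $z \in P-P$, every image of $z$ by a signed permutation lies in $2A-2A$. For each $j$, the vector $2z_i \e_j$ is the sum of two such images, so it lies in $4A-4A$. Since $z_i$ takes at least $|P|$ values, the set $4dA - 4dA$ has at least $|P|^d$ elements. By \eqref{e:doubling}, $|A| \gtrsim r^d$. Finally,
$$
\E[|K_{4n}|] \ge \E[|H \cap A|] \gtrsim \pi^2 r^d. \qedhere
$$
\end{proof}

\begin{prop}[arms from a box]
\label{p:boxarm}
For every $\eta \in (0,1)$, every large regular $r$ and every $n \ge r^{1+\eta}$,
$$
\P[\La_r \lra \dr\La_n] \le r^{\eta} \, \frac{\pi(n/2)}{\pi(r)} + \text{a negligible term},
$$
where the last term does not depend on $n$.
\end{prop}
\begin{proof}
Let $\zeta = \eta/(10d^2)$ and $s = \lceil r^{1+\zeta} \rceil$. By \eqref{e:twopoint}, $\|\1_{\La_s}\| \le C s^d \pi(r)$. Put $1/h = C\ell s^d\pi(r)$. By Lemma~\ref{l:tight}, the event $|K_s| > 1/h$ is negligible. With the notation of Lemma~\ref{l:collect}, Proposition~\ref{p:hyper} then gives
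$$
m \ge \frac{h}{2} \, \E\big[|K_s| \, ; \, |K_s| \le 1/h\big] \ge \frac{c}{\ell} \, r^{-(d+1)\zeta} \pi(r),
$$
so that $q \ge r^{-(d+2)\zeta}$. We apply that lemma with $M = \lceil r^{(d+3)\zeta} \rceil$, and write $\rho = 5Ms$. Outside a negligible event, every $x \in \La_r$ connected to $x + \dr\La_\rho$ is connected to at least $r^d\pi(r)$ points of $\La_{2\rho}$.

For large $r$, we have $2\rho \le n/2$. Hence, outside the same event, $\La_r \lra \dr\La_n$ implies that at least $r^d\pi(r)$ points of $\La_{2\rho}$ are connected to distance $n/2$. The expected number of such points is $|\La_{2\rho}| \, \pi(n/2) \le r^{d+\eta}\pi(n/2)$, and Markov's inequality completes the proof.
\end{proof}

\section{Cutsets at the critical point}
\label{s:cutsets}

The next result holds at all large scales, regular or not.

\begin{prop}[critical cutsets]
\label{p:cutsets}
For every $\eta > 0$ and every large $L$, there are an integer $J \in [1,L]$ and pairwise disjoint cutsets $\Gamma_1, \ldots, \Gamma_J$ of $\omega$ in $\mathcal A_L$, which are functions of $\omega$, such that
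$$
|\Gamma_j| \le C L^{d-1} \quad \text{ and } \quad \E[|\Gamma_j|] \le J \, L^{d-3+\eta}.
$$
\end{prop}
\begin{proof}
Let $\delta > 0$ be small. In this proof, the constant $C$ in $L^{C\delta}$ depends only on $d$. Let $r$ maximize $s^a\pi(s)$ among the integers $1 \le s \le L^{1-2\delta}$. Then $r$ is regular, and
\begin{equation}
\label{e:afterr}
\pi(L/8) \le L^{C\delta} (r/L)^a \, \pi(r).
\end{equation}
We set $R = \lceil 2r^{1+\delta} \rceil$ if $r > L^\delta$, and $R = 1$ otherwise. In both cases $R \le 3L^{1-\delta}$. Let $N$ be the maximal number of edge-disjoint crossings of $\mathcal A_R$. We claim that
\begin{equation}
\label{e:twofacts}
\E[N] \le L^{C\delta} \quad \text{ and } \quad \P[\La_{4R} \lra \dr\La_{L/2}] \le L^{C\delta} (R/L)^a.
\end{equation}
If $r \le L^\delta$, the first bound is trivial and the second follows from \eqref{e:afterr}. If $r > L^\delta$, we cover $\La_{4R}$ by $C(R/r)^d$ translates of $\La_r$. The second bound then follows from \eqref{e:afterr} and Proposition~\ref{p:boxarm} with $n = L/4$. For the first, Lemma~\ref{l:decay} and Proposition~\ref{p:boxarm}, used with an exponent smaller than $\kappa$ and $\delta$, show that $\P[\La_r \lra \dr\La_R] \le 1/2$. By the BK inequality, the expected maximal number of edge-disjoint open paths from $\La_r$ to $\dr\La_R$ is then at most $1$. Summing over the translates of $\La_r$ that meet $\La_R$, we obtain the claim.

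By Menger's theorem, for each $y \in R\Z^d$, the annulus $y + \mathcal A_R$ has a minimum cutset $\Gamma(y)$ whose size has the law of $N$. We choose it as a function of the configuration in this annulus. Its size is at most $CR^{d-1}$. Call $y$ \emph{active} if two edge-disjoint open paths join $y + \La_{4R}$ to $y + \dr\La_{L/2}$. This event does not depend on the edges of $y + \La_{4R}$. By \eqref{e:twofacts} and the BK inequality,
$$
\E\big[ |\Gamma(y)| \, ; \, y \text{ is active} \big] \le L^{C\delta} (R/L)^{2a}.
$$

Let $\rho_1, \ldots, \rho_J$ be the multiples of $10R$ in $[2L,3L]$, so that $J \ge cL/R$. Let $\Gamma_j$ be the union of the $\Gamma(y)$ over the active $y$ with $|y| = \rho_j$. These sets are pairwise disjoint and have size at most $CL^{d-1}$. A crossing of $\mathcal A_L$ visits $y + \La_R$ for some $y \in R\Z^d$ with $|y| = \rho_j$. It makes $y$ active and contains a crossing of $y + \mathcal A_R$, so it meets $\Gamma_j$. Finally, since $d-2-2a > 0$,
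$$
\E[|\Gamma_j|] \le L^{C\delta} (L/R)^{d-1-2a} \le J \, L^{d-2-2a+C\delta}.
$$
It remains to choose $a$ close enough to $1/2$ and $\delta$ small enough.
\end{proof}

\section{Cutsets under Bernoulli perturbation}
\label{s:perturb}

From now on, $p = p_c + \eps$ with $0 < \eps \le (1-p_c)/2$. We put $\beta = \min(\alpha,1)/(8d)$, where $\alpha$ is given by Theorem~\ref{t:feng}(i). The integer $L$ is large and at most $\eps^{-2}$.

Consider a configuration of $\mathcal A_L$ with no crossing. Let $K^-$ and $K^+$ be the sets of vertices connected in $\mathcal A_L$ to $\dr\La_L$ and to $\dr\La_{4L}$ respectively. An edge between $K^-$ and $K^+$ is called a \emph{contact}.

\begin{lem}[number of contacts]
\label{l:contacts}
Let $b(m) = C_0 (m L^{d-\beta} \log L)^{1/2}$, where $C_0$ is a large constant. For every $q \in [p_c,p]$, the following event $\mathcal G_q$ has probability at least $1-L^{-3d}$. For every integer $1 \le m \le L^{d-1/2}$, every configuration with no crossing that is obtained from $\omega^{(q)}$ by closing at most $m$ edges has at most $b(m)$ contacts.
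\end{lem}
\begin{proof}
We first consider $\omega^{(q)}$ itself. Let $s = \lceil L^{1/(8d)} \rceil$. A vertex $x \in K^- \cup K^+$ is within distance $s$ of the boundary of the annulus, or is connected to $x + \dr\La_s$. The latter event has probability at most $\pi(s) + C\eps s^d \le CL^{-\beta}$. These events are independent when $x$ varies in a coset of $(2s+1)\Z^d$. By Chernoff's bound in each coset,
$$
\P\big[ |K^- \cup K^+| > CL^{d-\beta} \big] \le C \exp(-cL^{d-1/4}).
$$

We now follow \cite{akn}. For a set $K$ of vertices, let $X(K)$ be the sum of $\omega_e^{(q)} - q$ over the edges of $\mathcal A_L$ with an endpoint in $K$. When there is no crossing, the contacts are closed, so their number is
$$
q^{-1} \big( X(K^- \cup K^+) - X(K^-) - X(K^+) \big).
$$
Each of these three sets can be explored edge by edge. Thus $X(K)$ is the value of a martingale with increments bounded by $1$, stopped after at most $2d|K|$ steps. By the maximal Azuma--Hoeffding inequality, the probability that there is no crossing and there are more than $b$ contacts is at most
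\begin{equation}
\label{e:akn}
6 \exp\big( -c \, b^2/L^{d-\beta} \big) + C\exp(-cL^{d-1/4}).
\end{equation}

Closing a given set of at most $m$ edges produces a configuration whose law has density at most $C^m$ with respect to that of $\omega^{(q)}$. There are at most $(CL^d)^m$ such sets. Hence the probability that $\mathcal G_q$ fails for a given $m$ is at most $L^{Cm}$ times \eqref{e:akn}, evaluated at $b = b(m)$. For $C_0$ large, the sum over $m \le L^{d-1/2}$ is at most $L^{-3d}$.
\end{proof}

\begin{prop}[repairing a cutset]
\label{p:repair}
Let $\Gamma$ be a cutset of $\omega$ in $\mathcal A_L$, which is a function of $\omega$ and satisfies $|\Gamma| \le CL^{d-1}$. There is a random set $\Pi \subset \omega^{(p)} \setminus \omega$ such that $\Gamma \cup \Pi$ is a cutset of $\omega^{(p)}$, and
$$
\E[|\Pi|] \le C \log L \, \Big( \eps \big( L^{d-\beta} \, \E[|\Gamma|] \big)^{1/2} + \eps^2 L^{d-\beta} + 1 \Big).
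$$
\end{prop}
\begin{proof}
Start from $\omega \setminus \Gamma$, which has no crossing, and let $q$ increase from $p_c$ to $p$. When an edge of $\mathcal A_L$ becomes open in $\omega^{(q)}$, we \emph{refuse} it if it is a contact of the current configuration, and we add it to the current configuration otherwise. No crossing is ever created. Hence $\Gamma \cup \Pi$ is a cutset of $\omega^{(p)}$, where $\Pi$ is the set of refused edges.

Let
$$
k = \Big\lceil C_1 \log L \, \Big( \eps \big( L^{d-\beta} |\Gamma| \big)^{1/2} + \eps^2 L^{d-\beta} + 1 \Big) \Big\rceil.
$$
A closed edge opens at rate $1/(1-q) \le C_2$, where $C_2 = 2/(1-p_c)$. If $C_1$ is large enough, then $C_2 \, \eps \, b(|\Gamma|+k) \le k/10$ and $e^{-k} \le L^{-3d}$. Since $\eps \le L^{-1/2}$, we also have $|\Gamma| + k \le L^{d-1/2}$.

As long as fewer than $k$ edges have been refused, the current configuration is obtained from $\omega^{(q)}$ by closing at most $|\Gamma|+k$ edges. At such a time $q$, if $\mathcal G_q$ holds, refusals occur at rate at most $C_2 b(|\Gamma|+k)$. Given $\omega$, the number of refusals made at these times is therefore dominated by a Poisson variable of mean $k/10$. It is at least $k$ with probability at most $e^{-k}$. By Lemma~\ref{l:contacts}, the expected number of refusals made at times when $\mathcal G_q$ fails is at most $CL^{d} L^{-3d}$.

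We have shown that $\P[|\Pi| \ge k] \le CL^{-2d}$. Since $|\Pi| \le CL^d$, we get $\E[|\Pi|] \le \E[k] + 1$, and the result follows by Jensen's inequality.
\end{proof}

\section{First-order expansion around $p = p_c$}
\label{s:expansion}

We can now state and prove the main result.

\begin{thm}[first-order expansion around $p = p_c$]
\label{t:main}
For every $d \ge 3$, there exist $t > 1$ and $C < \infty$ such that
$$
\sigma(p) \le C (p-p_c)^t \qquad (p_c \le p \le 1).
$$
In particular, $\sigma$ is differentiable at $p_c$, and $\sigma(p_c) = \sigma'(p_c) = 0$. Any $t < 4/(4-\beta)$ is admissible, with $C$ depending on $t$.
\end{thm}

\begin{proof}
\emph{Step 1: from the conductivity to the annulus.} We show that for every integer $L \ge 1$,
\begin{equation}
\label{e:annulus}
\sigma(p) \le 4 L^{2-d} \, \E[\cE_L(p)].
\end{equation}
For $y \in L\Z^d$, let $u_y$ be a minimizer for the conductance of $y + \mathcal A_L$, with values in $[0,1]$, chosen by a translation-covariant rule. For $j \in \Z$, let $f_j(x) = 1$ if $x_1 \ge 4Lj$, and let
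$$
f_j(x) = \max\{ u_y(x) : y \in L\Z^d, \ y_1 = 4Lj \} \qquad \text{if } x_1 \le 4Lj.
$$
The two definitions agree when $x_1 = 4Lj$, and $f_j(x) = 0$ when $x_1 \le 4L(j-1)$. Let $v = 4L \sum_j (f_j - \1_{j \le 0})$. On each edge, at most one of the $f_j$ has a non-zero gradient, so
$$
|\nabla v(e)|^2 \le 16 L^2 \sum_{y \in L\Z^d, \ y_1 \in 4L\Z} |\nabla u_y(e)|^2.
$$
The mean energy of $v$ per site is thus at most the right-hand side of \eqref{e:annulus}. The field $v(x) - x_1$ is bounded, and is stationary under the translations of $4L\Z^d$. We average it over the $(4L)^d$ translates of the whole construction. This gives a stationary field, and by convexity does not increase the mean energy. Using this field in \eqref{e:defsigma}, we obtain \eqref{e:annulus}.

\emph{Step 2: the conductance of the annulus.} Let $\eta > 0$, and let $L \le \eps^{-2}$ be large. Take $\Gamma_1,\ldots,\Gamma_J$ from Proposition~\ref{p:cutsets}, and let $\Pi_1,\ldots,\Pi_J$ be the sets associated with them by Proposition~\ref{p:repair}. Write $\cE = \cE_L(p)$. Let $I_e$ be the absolute value of the current through $e$ in $\omega^{(p)}$, when a unit difference of potential is applied to $\mathcal A_L$. Both the total current and $\sum_e I_e^2$ are equal to $\cE$. All the current passes through each cutset, so
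\begin{equation}
\label{e:flux}
\cE \le \frac1J \sum_{j=1}^J \sum_{e \in \Gamma_j} I_e + \frac1J \sum_{j=1}^J \sum_{e \in \Pi_j} I_e.
\end{equation}
The currents are functions of $\omega^{(p)}$. Given $\omega^{(p)}$, each open edge is closed in $\omega$ with probability $\eps/p$. Therefore
$$
\E\Big[ \sum_{e \in \Pi_j} I_e^2 \Big] \le \E\Big[ \sum_{e \in \omega^{(p)} \setminus \omega} I_e^2 \Big] = \frac{\eps}{p} \, \E[\cE].
$$
We take expectations in \eqref{e:flux} and use the Cauchy--Schwarz inequality. Since the $\Gamma_j$ are disjoint,
$$
\E[\cE] \le \frac1J \Big( \sum_j \E[|\Gamma_j|] \Big)^{1/2} \E[\cE]^{1/2} + \max_j \E[|\Pi_j|]^{1/2} \Big( \frac{\eps}{p} \, \E[\cE] \Big)^{1/2}.
$$
Recall that $\E[|\Gamma_j|] \le J L^{d-3+\eta} \le L^{d-2+\eta}$. With Proposition~\ref{p:repair}, we arrive at
\begin{equation}
\label{e:final}
L^{2-d} \, \E[\cE_L(p)] \le C L^{\eta} \Big( L^{-1} + \eps^2 L^{1-\beta/2} + \eps^3 L^{2-\beta} \Big),
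\end{equation}
where a term $\eps L^{2-d}$ was absorbed into $L^{-1}$.

\emph{Step 3: choice of the scale.} Let $t_0 = 4/(4-\beta)$, which belongs to $(1,2)$, and let $L = \lfloor \eps^{-t_0} \rfloor$. Then $\eps \le L^{-1+\beta/4}$, so each of the three terms in the parentheses in \eqref{e:final} is at most $L^{-1}$. By \eqref{e:annulus}, $\sigma(p_c+\eps) \le C\eps^{t_0(1-\eta)}$ for all small $\eps$. Since $\eta$ is arbitrary, and $\sigma$ is non-decreasing with values in $[0,1]$, the theorem follows.
\end{proof}

\begin{rem}
By \cite{gz}, the function $\sigma$ is smooth on $(p_c,1]$. Together with Theorem~\ref{t:main}, this shows that $\sigma$ is differentiable at every point of $[0,1]$. For $d \ge 3$, the existence of a first-order expansion around every value of the parameter, proved in \cite{mourrat} under uniform ellipticity, thus also holds for percolation.
\end{rem}

\begin{rem}
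Letting $\eps$ tend to $0$ in \eqref{e:final}, we get $\E[\cE_L(p_c)] \le L^{d-3+o(1)}$. In dimension $3$, the mean conductance of a critical annulus therefore grows more slowly than any positive power of its size.
\end{rem}

\begin{rem}
The proof also applies to elliptic media of high contrast. Give the conductance $\gamma \in (0,1]$ to the closed edges, and call $\sigma(p,\gamma)$ the homogenized conductivity. The function $v$ of Step~1 has gradient at most $4L$, so the bound \eqref{e:annulus} holds with an additional term $C\gamma L^2$. Taking for $L$ the integer part of $\min(\eps^{-t_0}, \gamma^{-1/3})$, we obtain that for every $t < t_0$ and $u < 1/3$,
$$
\sigma(p,\gamma) = O\big( (p-p_c)^t + \gamma^{u} \big) \qquad (p \ge p_c).
$$
\end{rem}

\begin{thebibliography}{99}

\bibitem{akn} M.~Aizenman, H.~Kesten, C.M.~Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} \textbf{111} (1987).

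\bibitem{ad} S.~Armstrong, P.~Dario. Elliptic regularity and quantitative homogenization on percolation clusters. \emph{Comm. Pure Appl. Math.} \textbf{71} (2018).

\bibitem{cc} J.T.~Chayes, L.~Chayes. Bulk transport properties and exponent inequalities for random resistor and flow networks. \emph{Comm. Math. Phys.} \textbf{105} (1986).

\bibitem{dmmy} I.~Djankovi\'c, M.~Markering, J.~Miller, Y.~Yuan. The scaling limit of random walk and the intrinsic metric on planar critical percolation. Preprint, arXiv:2604.14122.

\bibitem{dpr} A.~Drewitz, A.~Pr\'evost, P.-F.~Rodriguez. Critical exponents for a percolation model on transient graphs. \emph{Invent. Math.} \textbf{232} (2023).

\bibitem{dg} M.~Duerinckx, A.~Gloria. Analyticity of homogenized coefficients under Bernoulli perturbations and the Clausius--Mossotti formulas. \emph{Arch. Ration. Mech. Anal.} \textbf{220} (2016).

\bibitem{feng} Y.~Feng. Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher. Preprint, arXiv:2612.24674.

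\bibitem{golden} K.~Golden. Exponent inequalities for the bulk conductivity of a hierarchical model. \emph{Comm. Math. Phys.} \textbf{143} (1992).

\bibitem{grimmett} G.~Grimmett. \emph{Percolation}, second edition. Springer (1999).

\bibitem{ghl} C.~Gu, T.~Hutchcroft, X.~Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. Preprint, arXiv:2611.30115.

\bibitem{gz} C.~Gu, W.~Zhao. The diffusivity of supercritical Bernoulli percolation is infinitely differentiable. Preprint, arXiv:2506.07158.

\bibitem{hut} T.~Hutchcroft. Power-law bounds for critical long-range percolation below the upper-critical dimension. \emph{Probab. Theory Related Fields} \textbf{181} (2021).

\bibitem{kirk} S.~Kirkpatrick. Percolation and conduction. \emph{Rev. Modern Phys.} \textbf{45} (1973).

\bibitem{kn} G.~Kozma, S.~Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. Preprint (2024).

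\bibitem{lt} B.J.~Last, D.J.~Thouless. Percolation theory and electrical conductivity. \emph{Phys. Rev. Lett.} \textbf{27} (1971).

\bibitem{mourrat} J.-C.~Mourrat. First-order expansion of homogenized coefficients under Bernoulli perturbations. \emph{J. Math. Pures Appl.} \textbf{103} (2015).

\bibitem{tv} T.~Tao, V.~Vu. \emph{Additive combinatorics}. Cambridge University Press (2006).

\bibitem{qm} \emph{Quasi-multiplicativity and scaling relations in three-dimensional critical percolation}. Preprint, arXiv:2612.50439.

\end{thebibliography}

\end{document}
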